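\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\inj}{\operatorname{inj}}

\title{Counting trees by re-rooting:\\ a short proof of the sharp lower bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Wilson proved that an $n$-vertex graph of average degree $d\ge d_0(t)$ contains at least $nd(d-1)\cdots(d-t+1)$ labelled copies of every tree with $t$ edges, where $d_0(t)=O(t^4)$, and he determined the cases of equality. We give a short proof based on one injection and a double count. It gives the inequality for all $d\ge t-1$, as conjectured by Mubayi and Verstra\"ete, and the cases of equality for all $d>t-1$. The same argument proves their counting conjecture for tight trees in hypergraphs.
\end{abstract}

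\section{Introduction}

An \emph{embedding} of $T$ in $G$ is an injective map $V(T)\to V(G)$ that sends edges to edges. Let $\inj(T,G)$ be the number of embeddings, and write $(d)_t=d(d-1)\cdots(d-t+1)$.

\begin{theorem}\label{main}
Let $T$ be a tree with $t\ge1$ edges, and let $G$ be an $n$-vertex graph of average degree $d\ge t-1$. Then
\[
\inj(T,G)\ge n\,(d)_t .
\]
Suppose moreover that $d>t-1$. If $T$ has diameter at least $3$, equality holds if and only if $G$ is a disjoint union of cliques on $d+1$ vertices. If $T$ has diameter $2$, equality holds if and only if $G$ is $d$-regular.
\end{theorem}

\paragraph{Previous results.}
Erd\H{o}s and Simonovits~\cite{ES} proved the bound for paths up to a factor $1-o(1)$ as $d\to\infty$. Mubayi and Verstra\"ete~\cite{MV} proved it for all trees up to a factor $1-O_t(d^{-2})$, under a minimum degree condition, and conjectured the exact bound for large degrees. Wilson~\cite{W} proved the exact bound and the equality statement for $d\ge d_0(t)$, with $d_0(t)=O(t^4)$. He reduces to graphs of large minimum degree, computes the entropy of a random greedy embedding, and balances three error terms.

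The bound for all $d\ge t-1$ is posed as a problem in \cite[Section 2.2]{MVK}, where it is recorded as open even for paths; see also~\cite{W}. The paper \cite{MVK} also reports unverified proofs by GPT-6 Astra for $d=\Omega(t^3)$, and for $d=\Omega(t^2)$ in the case of paths.

The full range implies the Erd\H{o}s--S\'os conjecture, which says that $\inj(T,G)>0$ when $d>t-1$. That conjecture was recently proved by GPT-6 Astra by counting vertex orderings; see \cite[Appendix B.4]{AB}. Riordan and Scott~\cite{RS} simplified the proof and determined the $T$-free graphs with $d=t-1$. Mubayi and Verstra\"ete \cite[Section 7]{MVD} record that the method yields $\inj(T,G)\ge tn(d-t+1)$.

\paragraph{What is new.}
Theorem~\ref{main} contains Wilson's theorem with $d_0(t)=t$, and settles the problem above. Its proof, in Sections~\ref{ineq} and~\ref{equal}, is self-contained. It needs no entropy, no error estimates and no reduction to large minimum degree. The Erd\H{o}s--S\'os theorem is a consequence and is not used. Section~\ref{hyper} adds the extension to hypergraphs.

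We borrow two ideas from the proof of the Erd\H{o}s--S\'os theorem, as presented in \cite{AB,MVK,RS}. One is to count orderings of $V(G)$ that begin with the root. The other is to move blocks whose ends can be recognised afterwards. Our addition is to classify the copies of $T$ in an ordering by how many available neighbours are skipped at each step. A single re-rooting injection gives a lower bound for every class, and these bounds add up to a binomial coefficient.

\section{The inequality}\label{ineq}

If $t=1$, then $\inj(T,G)=nd$, so assume $t\ge2$. List the vertices of $T$ as $x_0,\dots,x_t$ so that each $x_i$ with $i\ge1$ has exactly one earlier neighbour $x_{p(i)}$. Let $T_k$ be the subtree on $x_0,\dots,x_k$.

An \emph{ordering} is a word in which each vertex of $G$ appears exactly once. For $1\le k\le t$, a \emph{$k$-layout} is an ordering together with a decomposition of it as
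\[
v_0\;W_1\;v_1\;W_2\;v_2\;\cdots\;W_k\;v_k\;W_{k+1},
\]
where $x_i\mapsto v_i$ is an embedding of $T_k$ and the $W_i$ are words, possibly empty. The \emph{type} of the layout is the sequence of positive integers $(a_2,\dots,a_k)$ given by
\[
a_i=1+\bigl(\text{number of neighbours of $v_{p(i)}$ in $W_i$}\bigr).
\]
In other words, $v_i$ is the $a_i$-th neighbour of $v_{p(i)}$ after $v_{i-1}$. The type records nothing about $W_1$ or $W_{k+1}$.

\begin{lemma}\label{key}
Fix $1\le k<t$, a type $(a_2,\dots,a_k)$ and an integer $s\ge0$. Consider the $k$-layouts of this type in which $W_{k+1}$ contains exactly $s$ neighbours of $v_{p(k+1)}$. There is an injection that sends each such layout to an ordering beginning with its vertex $v_{p(k+1)}$. In particular, there are at most $n!$ such layouts.
\end{lemma}

\begin{proof}
For $2\le i\le k+1$, say that $x_{p(i)}$ \emph{owns} the index $i$. Each vertex $x$ of $T_k$ owns exactly $\deg_{T_k}(x)-1$ of the indices $2,\dots,k$, namely one for each edge at $x$ other than the first one added. The vertex $x_{p(k+1)}$ also owns $k+1$. Therefore, \emph{if we root $T_k$ at $x_{p(k+1)}$, every vertex owns exactly as many indices as it has children.}

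Using this new root, list the vertices of $T_k$ as $y_0=x_{p(k+1)},y_1,\dots,y_k$, with parents before children. By the previous paragraph, we can list the indices $2,\dots,k+1$ as $i_1,\dots,i_k$ so that the parent of $y_j$ owns $i_j$. Fix these two lists, which depend only on $T$ and $k$. Given a layout, let $u_j$ be the image of $y_j$, and send the layout to the ordering
\[
u_0\;W_{i_1}\;u_1\;W_{i_2}\;u_2\;\cdots\;W_{i_k}\;u_k\;W_1 .
\]

We recover the layout by reading this ordering from left to right. The first letter is $u_0$. Suppose we have located $u_0,\dots,u_{j-1}$. One of them is $w=v_{p(i_j)}$, the image of the parent of $y_j$, and we know which one. The number $b$ of neighbours of $w$ in $W_{i_j}$ is prescribed: it is $a_{i_j}-1$ if $i_j\le k$, and $s$ if $i_j=k+1$. Since $u_j$ is adjacent to $w$, it is the $(b+1)$-st neighbour of $w$ after $u_{j-1}$. This determines $u_j$ and $W_{i_j}$. What remains after $u_k$ is $W_1$.
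\end{proof}

For example, if $T$ is the path $x_0x_1x_2x_3x_4$ and $k=3$, the injection is
\[
v_0\,W_1\,v_1\,W_2\,v_2\,W_3\,v_3\,W_4\ \longmapsto\ v_3\,W_4\,v_2\,W_3\,v_1\,W_2\,v_0\,W_1 .
\]

\begin{proof}[Proof of the inequality in Theorem~\ref{main}]
Fix a sequence $a=(a_2,\dots,a_t)$ of positive integers, and put $|a|=a_2+\dots+a_t$. Let $c_k(a)$ be the number of $k$-layouts of type $(a_2,\dots,a_k)$. A $1$-layout consists of an ordered edge $(v_0,v_1)$ and an ordering beginning with $v_0$, so
\[
c_1(a)=nd\,(n-1)!=d\,n!.
\]

Let $1\le k<t$, and take a layout counted by $c_k(a)$. If $W_{k+1}$ contains at least $a_{k+1}$ neighbours of $v_{p(k+1)}$, mark the $a_{k+1}$-th of them as $v_{k+1}$. This gives a layout counted by $c_{k+1}(a)$, and different layouts remain different. By Lemma~\ref{key} with $s=0,\dots,a_{k+1}-1$, at most $a_{k+1}\,n!$ layouts cannot be extended in this way. Hence
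\begin{equation}\label{step}
c_{k+1}(a)\ge c_k(a)-a_{k+1}\,n!.
\end{equation}
Writing $z^+=\max(z,0)$, we conclude that
\begin{equation}\label{type}
c_t(a)\ge n!\,(d-|a|)^+ .
\end{equation}

Each embedding of $T$ occurs in exactly $(n-1)!/t!$ of the $t$-layouts, since the ordering must begin with $v_0$ and contain $v_1,\dots,v_t$ in this order. Summing \eqref{type} over all types therefore gives
\begin{equation}\label{sum}
\inj(T,G)=\frac{t!}{(n-1)!}\sum_a c_t(a)\ \ge\ n\,t!\,B(d),
\qquad\text{where } B(z)=\sum_a (z-|a|)^+ .
\end{equation}
For an integer $m\ge0$, the sum $B(m)$ counts the sequences $(a_1,\dots,a_t)$ of positive integers with sum at most $m$, so $B(m)=\binom mt$. Also, $B$ is linear between consecutive integers. The function $(z)_t$ is strictly convex for $z\ge t-1$, because it is a polynomial in $z-t+1$ of degree $t\ge2$ with nonnegative coefficients. Thus
\begin{equation}\label{convex}
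t!\,B(d)\ge (d)_t,\qquad\text{with equality only if $d$ is an integer.}
\end{equation}
Together, \eqref{sum} and \eqref{convex} give $\inj(T,G)\ge n(d)_t$.
\end{proof}

\section{The cases of equality}\label{equal}

Suppose that $G$ is a disjoint union of copies of $K_{d+1}$, or that $T$ is a star and $G$ is $d$-regular. Embedding $T$ one vertex at a time, starting from the centre in the case of a star, shows that $\inj(T,G)=n(d)_t$.

Conversely, suppose that $t\ge2$, $d>t-1$ and $\inj(T,G)=n(d)_t$. By \eqref{sum} and \eqref{convex}, $d$ is an integer, so $d\ge t$, and \eqref{type} is an equality for every $a$. Let $y=x_{p(t)}$ be the neighbour of the leaf $x_t$.

\medskip
\noindent(i) \emph{Every vertex of $G$ is the image of $y$ under some embedding of $T_{t-1}$.}

Take $a=(1,\dots,1)$. Since $c_t(a)=n!\,(d-t+1)$, every step \eqref{step} is an equality. So exactly $n!$ layouts fail to extend at the last step, and the injection of Lemma~\ref{key}, with $k=t-1$ and $s=0$, reaches every ordering. The first letter of that ordering is the image of $y$.

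\medskip
\noindent(ii) \emph{For every embedding $x_i\mapsto v_i$ of $T_{t-1}$, the image of $y$ has at most $d-t+1$ neighbours outside $\{v_0,\dots,v_{t-1}\}$.}

Suppose it has $m\ge1$ such neighbours. Take an ordering beginning with $v_0v_1\cdots v_{t-1}$, and mark the last of these $m$ neighbours as $v_t$. This is a $t$-layout of type $a=(1,\dots,1,m)$, so $c_t(a)>0$. Equality in \eqref{type} now gives $d>|a|=t-2+m$.

\medskip
By (i) and (ii), every vertex of $G$ has degree at most $(t-1)+(d-t+1)=d$. Hence $G$ is $d$-regular, which settles the case of diameter $2$. Applying (ii) again, we see that in every embedding of $T_{t-1}$ the image of $y$ is adjacent to all the other $t-1$ image vertices.

If $T$ has diameter at least $3$, then some vertex is at distance $2$ from $y$, so $T_{t-1}$ contains a path $yy'y''$. Let $uu'u''$ be any path in $G$. Since all degrees are at least $t$, the map $(y,y',y'')\mapsto(u,u',u'')$ extends greedily to an embedding of $T_{t-1}$. So $u$ is adjacent to $u''$. (A similar greedy step is used for $d=t-1$ in~\cite{RS}.) Thus every component of $G$ is a clique, and by regularity it has $d+1$ vertices. This completes the proof of Theorem~\ref{main}.\qed

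\section{Tight trees}\label{hyper}

Let $r\ge2$. An $r$-uniform hypergraph without isolated vertices is a \emph{tight tree} if its edges can be listed as $e_i=f_i\cup\{x_i\}$, $1\le i\le t$, with $|f_i|=r-1$, so that for $i\ge2$ the set $f_i$ lies in an earlier edge and the vertex $x_i$ lies in no earlier edge. Call such a list a \emph{construction from $f_1$}. Since $(d)_t$ is increasing for $d\ge t-1$, the next theorem is equivalent to Conjecture~2 of~\cite{MVK}.

\begin{theorem}
Let $T$ be an $r$-uniform tight tree with $t\ge1$ edges. Let $H$ be an $r$-uniform hypergraph with $n\ge r$ vertices and $\frac dr\binom n{r-1}$ edges, where $d\ge t-1$. Then
\[
\inj(T,H)\ge (r-1)!\binom n{r-1}(d)_t .
\]
\end{theorem}

\begin{proof}
The case $t=1$ is an identity, so let $t\ge2$. Let $T_k$ be formed by $e_1,\dots,e_k$. A \emph{face} is an $(r-1)$-subset of an edge. Re-rooting requires two facts.

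(a) \emph{$T_k$ has a construction from any of its faces $f$.} Use induction on $k$, the case $k=1$ being clear. If $f$ is a face of $T_{k-1}$, construct $T_{k-1}$ from $f$ and then add $e_k$. Otherwise $f\subset e_k$. In that case begin with $e_k$, and continue with a construction of $T_{k-1}$ from $f_k$. This is valid because $e_k\cap V(T_{k-1})=f_k$.

(b) \emph{In any construction $g_1\cup\{y_1\},\dots,g_k\cup\{y_k\}$ of $T_k$, a face $g$ that lies in $m$ edges occurs exactly $m-1$ times among $g_2,\dots,g_k$.} The first edge containing $g$ contributes no occurrence. Every later edge $g_j\cup\{y_j\}$ containing $g$ has $y_j\notin g$, so $g_j=g$.

Fix an order on $V(T)$, so that the image of a face under an embedding $\varphi$ can be written as a word. A $k$-layout is now an ordering of $V(H)$ decomposed as
\[
\varphi(f_1)\;W_1\;\varphi(x_1)\;\cdots\;W_k\;\varphi(x_k)\;W_{k+1},
\]
where $\varphi$ embeds $T_k$ in $H$. Define its type as before, reading ``neighbour of $v_{p(i)}$'' as ``vertex that forms an edge of $H$ with $\varphi(f_i)$''. Then $c_1(a)=r!\,|E(H)|\,(n-r+1)!=d\,n!$.

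For $k<t$, use (a) to fix a construction $g_j\cup\{y_j\}$, $1\le j\le k$, of $T_k$ from $g_1=f_{k+1}$. By (b), we can list $2,\dots,k+1$ as $i_1,\dots,i_k$ so that $g_j=f_{i_j}$. Send each $k$-layout to the ordering
\[
\varphi(g_1)\;W_{i_1}\;\varphi(y_1)\;\cdots\;W_{i_k}\;\varphi(y_k)\;W_1 .
\]
Fix the type and the number $s$ of vertices in $W_{k+1}$ that form an edge with $\varphi(f_{k+1})$. The map is then injective, by the same left-to-right reading as in Lemma~\ref{key}. Indeed, $g_j\subseteq g_1\cup\{y_1,\dots,y_{j-1}\}$, so $\varphi(g_j)$ is known when we look for $\varphi(y_j)$, and the number of vertices of $W_{i_j}$ that form an edge with it is prescribed.

Hence \eqref{step} and \eqref{type} hold unchanged. Each embedding of $T$ occurs in $(n-r+1)!/t!$ of the $t$-layouts. Summing over types and using \eqref{convex}, we obtain
\[
\inj(T,H)\ge\frac{n!}{(n-r+1)!}\,t!\,B(d)\ge (r-1)!\binom n{r-1}(d)_t .\qedhere
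\]
\end{proof}

\end{document}
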